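\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\BX}{\mathbb{X}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
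\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{On the periods of deformations of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
By work of Hartl and Faltings, the period morphism maps a Rapoport-Zink space onto the admissible locus. We prove that this whole image is already attained on the tube of an explicit closed subset of the special fibre, which is often discrete. For instance, every $p$-divisible group with supersingular reduction is geometrically isogenous to one with superspecial reduction. We deduce the answer to Grothendieck's question for simple minimal groups of dimension $d$ and height $h\equiv\pm1\bmod\min(d,h-d)$: every closed point of the Grassmannian is the period of a deformation. For a dense set of other slopes we show that no group has this property.

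\medskip
\begin{center}\bfseries R\'esum\'e\end{center}

\noindent
Nous montrons que l'image du morphisme des p\'eriodes est d\'ej\`a atteinte sur le tube d'un ferm\'e explicite, souvent discret, de la fibre sp\'eciale. Ceci r\'esout la question de Grothendieck pour les groupes simples minimaux tels que $h\equiv\pm1\bmod\min(d,h-d)$. Nous construisons des contre-exemples pour un ensemble dense d'autres pentes.
\end{abstract}

\section{Deformations and their periods}

Let $k$ be an algebraic closure of $\BF_p$, put $W:=W(k)$ and $K_0:=W[\frac1p]$, and let $\Cp$ be the completion of an algebraic closure $\bar K_0$. Consider a Barsotti-Tate group $\BX$ over $k$ with height $h$, dimension $d$ and codimension $c:=h-d$. We write $D$ for its covariant isocrystal, $J$ for the automorphism group of $D$, and $\CF$ for the Grassmannian of $c$-planes in $D$. The \emph{period} of a deformation $X$ of $\BX$ over $\CO_K$, where $K/K_0$ is finite, is its Hodge filtration $(\Lie X^\vee)^\vee_K\subset D_K$.

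\begin{problem}\label{Prob} (Grothendieck \cite[p.~435]{Gro})
Determine the set $\CP(\BX)$ of closed points of $\CF$ which are periods of deformations of $\BX$.
\end{problem}

Rapoport and Zink \cite{RZ} enlarged the deformation space to the formal scheme $\CG$ of deformations up to quasi-isogeny. They defined an \'etale $J$-equivariant period morphism $\pi:\CG^\an\to\CF^\an$ of Berkovich spaces.

\begin{theorem}\label{ThmHartl} (Hartl \cite{Ha1,Ha2}, Faltings \cite{Fal}; see also \cite{SW})\\
The image of $\pi$ is the admissible locus $\CF_a^\an$. This is an open subspace whose classical points are the weakly admissible ones.
\end{theorem}

The space $\CF^\an_a$ has since been studied for general reductive groups; see for example \cite{CFS,GL}. However, it depends only on the isogeny class of $\BX$, whereas Problem~\ref{Prob} concerns $\BX$ itself. For a closed subset $Z\subset\CG_\red$ let $\tube{Z}\subset\CG^\an$ be its \emph{tube}, the open set of points specializing into $Z$. The tube $\tube{\BX}$ of the base point is an open polydisc, and $\CP(\BX)$ is the set of classical points of $\pi(\tube{\BX})$. So one would like to know how small a part of $\CG^\an$ still has full image. The closest results are the following.

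\begin{theorem}\label{ThmKnown}
(a) (Gross-Hopkins \cite{GH}) If $\BX$ is connected and $d=1$, then $\pi(\tube{\BX})=\CF^\an$.

(b) (Fargues \cite{Far}) If $D$ is simple, then the locus in $\CG^\an$ where the finite flat group scheme $X[p]$ is semistable maps onto $\CF_a^\an$.
\end{theorem}

In (a) the scheme $\CG_\red$ has dimension zero, and the condition in (b) is not a condition on the special fibre. The difficulty with prescribing the special fibre is that few isogenies lift. For example, Kisin, Lam, Shankar and Srinivasan \cite{KLSS} proved that the isogeny class of an abelian variety with supersingular reduction over a $p$-adic field has only finitely many reductions.

In Section~\ref{Sect3} we nevertheless show, for every $\BX$, that
\[
\pi(\tube{\CZ})=\CF^\an_a,
\]
where $\CZ\subset\CG_\red$ is the locus on which the $a$-number and its higher analogues are all maximal (Theorem~\ref{ThmMain}). Often $\CZ$ is the discrete set of minimal groups. This happens if $\BX$ is supersingular, if $\min(c,d)\le3$, or if $h\le9$. As a consequence we solve Problem~\ref{Prob} for simple minimal $\BX$ with $h\equiv\pm1\bmod\min(c,d)$ (Theorem~\ref{ThmGroth}). One might then expect that the minimal groups always suffice. We disprove this in Section~\ref{Sect4}. Both arguments rest on a semicontinuity property which we establish first.

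\section{Some properties of the reduction map}

We use covariant Dieudonn\'e modules $(M,F,V)$ over algebraically closed fields, so that $M/VM$ is the Lie algebra. \emph{Slopes} are those of $V$. Thus \'etale groups have slope $0$. For two lattices in an isocrystal we set
\[
\delta(M',M):=\operatorname{length}\bigl((M'+M)/M\bigr).
\]
This is the maximum of $-\ord_p$ over all minors, the empty one included, of the matrix expressing a basis of $M'$ in a basis of $M$.

The simple isocrystal of slope $d/h$ is spanned by vectors $e_n$, $n\in\BZ$, with $pe_n=e_{n+h}$ and $Ve_n=e_{n+d}$. It has a valuation $v$ for which $e_0,\dots,e_{h-1}$ is an orthogonal basis and $v(e_n)=n/h$. Its endomorphisms form a division algebra, and $v(jx)=\ord_p(j)+v(x)$ for each of them. Following Oort \cite{Oort}, a Dieudonn\'e module is \emph{minimal} if it is isomorphic to a direct sum of lattices of the form $\{v\ge t\}$. In a simple isocrystal these are the only minimal lattices.

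\begin{lemma}\label{LemMin}
A lattice $M$ in a simple isocrystal of height $h$ is minimal if it is stable under a semilinear operator $A$ with $v(Ax)=v(x)+1/h$ for all $x$.
\end{lemma}

\begin{proof}
If $x\in M$ has the least valuation, then the $A^nx$ for $n\ge0$ span $\{v\ge v(x)\}$.
\end{proof}

Let $C$ be a complete algebraically closed extension of $K_0$. A \emph{pair} $(U,H)$ over $C$ consists of a $\BQ_p$-vector space $U$ of finite dimension $h$ and a subspace $H\subset U_C$ of dimension $d$. On the Fargues-Fontaine curve \cite{FF} of $C$, with its point $\infty$, it defines the vector bundle
\[
U\otimes\CO\;\subset\;\CE(U,H)\;\subset\;U\otimes\CO(1)
\]
of sections whose value at $\infty$ lies in $H$. This bundle has rank $h$ and degree $d$. Subspaces and quotients of $U$ inherit the structure of a pair, and $\CE$ is exact on the resulting short sequences. The dual pair $(U^\vee,H^\perp)$ has the bundle $\CE^\vee(1)$.

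\begin{theorem}\label{ThmSW} (Scholze-Weinstein \cite[Theorems B and 5.1.4, Proposition 5.1.6]{SW})\\
Barsotti-Tate groups $X$ over $\CO_C$ are equivalent to pairs $(U,H)$ together with a lattice $T\subset U$. Here $T=T_pX$, and $H$ is the kernel of the Hodge-Tate map $T\otimes C\to\omega_{X^\vee}\otimes C$. The bundle $\CE(U,H)$ is the one attached to the isocrystal of $X$ modulo $p$, and its slopes are those of the special fibre. The image of $U_C$ in its fibre at $\infty$ is the Hodge filtration.
\end{theorem}

For a fixed pair we write $X(T)$ for the group belonging to a lattice $T$, and $M(T)$ for the Dieudonn\'e module of its special fibre. All the $M(T)$ lie in one isocrystal. The \emph{reduction map} $T\mapsto M(T)$ preserves inclusions and their colengths, and commutes with multiplication by $p$.

Let $(U,H_n)$ be pairs over a field $C_1$, with reduction maps $M_n$, and let $(U,H)$ be a pair over $C$. We write $H_n\to H$ if the corresponding points converge in the $K_0$-analytic Grassmannian. Related comparisons of special fibres with Hodge-Tate periods were made in \cite{How,And}.

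\begin{proposition}\label{PropSemi}
Assume $H_n\to H$. Fix lattices $T,T'\subset U$ and $\tau=p^iV^j$ with $i,j\in\BZ$. Then
\[
\delta\bigl(\tau M_n(T'),M_n(T)\bigr)\;\le\;\delta\bigl(\tau M(T'),M(T)\bigr)\qquad\text{for }n\gg0.
\]
In particular $\tau M(T')\subset M(T)$ implies $\tau M_n(T')\subset M_n(T)$ for $n\gg0$.
\end{proposition}

\begin{proof}
We may assume that $T'\subset T$ and, after passing to a subsequence, that the inequality fails for all $n$. The Hopf algebras of the $X_n(T)[p^m]$ are free of rank independent of $n$. Their products define a Barsotti-Tate group over $\CO_{C_1}^\BN$, and likewise for $T'$. So we obtain an isogeny $X^*(T')\to X^*(T)$ over the ultrapower $R$ of $\CO_{C_1}$ with respect to a non-principal ultrafilter.

The ring $R$ is a valuation ring with algebraically closed fraction field. Let $\Fp$ be the radical of $pR$. The $p$-adic completion of $R_\Fp$ is the ring of integers of a complete algebraically closed field $C^*$. Modulo $p^m$ the Hodge-Tate map depends only on the $p^m$-torsion and commutes with base change. Hence the subspace $H^*\subset U_{C^*}$ belonging to $X^*(T)$ is the ultralimit of the $H_n$. It therefore defines the same Berkovich point as $H$, and the two become equal over a common extension of $C$ and $C^*$. By Theorem~\ref{ThmSW} our isogeny becomes isomorphic there to $X(T')\to X(T)$.

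Now restrict it to the perfect valuation ring $R/\Fp$. The Dieudonn\'e modules are free over $W(R/\Fp)$ and commute with base change. At the generic point the number $\delta$ equals $\delta(\tau M(T'),M(T))$, by what we just saw. The $p$-adic order of a minor can only grow under specialization, so $\delta$ is at most this number at the closed point. Such a bound expresses the vanishing of finitely many Witt components of the minors. The residue field of $R$ is the ultrapower of that of $C_1$, so the bound holds for infinitely many $n$. This is a contradiction.
\end{proof}

\section{The construction of $\CZ$}\label{Sect3}

For a fraction $\theta=s/r\in(0,1)$ in lowest terms put $\tau_\theta:=p^{-s}V^r$. The following term is borrowed from Willis \cite{Wil}.

\begin{definition}
A Dieudonn\'e module $M$ is \emph{$\theta$-tidy} if it is the direct sum of its parts $M_-$, $M_0$, $M_+$ of slopes $<\theta$, $=\theta$, $>\theta$, and
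\[
\tau_\theta^{-1}M_-\subset M_-,\qquad \tau_\theta M_0=M_0,\qquad \tau_\theta M_+\subset M_+.
\]
It is \emph{tidy} if it is $\theta$-tidy for all $\theta$ in $\Theta:=\{\frac1m,\,1-\frac1m:m\ge2\}$. We let $\CZ\subset\CG_\red$ be the set of points with tidy geometric fibre.
\end{definition}

Tidiness is preserved by duality. Minimal modules are $\theta$-tidy for every $\theta$.

\begin{lemma}\label{LemTidy}
Let $\lambda_1,\dots,\lambda_h$ be the slopes of $M$ and put $\nu_\theta:=\sum_i\max(0,s-r\lambda_i)$. Then $\delta(\tau_\theta M,M)\ge\nu_\theta$, with equality if and only if $M$ is $\theta$-tidy. In particular, if all slopes are $\ge\theta$, then $M$ is $\theta$-tidy if and only if $\tau_\theta M\subset M$.
\end{lemma}

\begin{proof}
The minima of the Hodge and Newton polygons of $\tau_\theta$ are $-\delta(\tau_\theta M,M)$ and $-\nu_\theta$. So the inequality is Mazur's. If the minima agree, the polygons meet at both ends of the (possibly degenerate) horizontal segment of the Newton polygon. Then the Hodge-Newton decomposition \cite[Theorem 1.6.1]{Katz} shows that $M$ is $\theta$-tidy. The converse is clear.
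\end{proof}

We have $\tau_{1/m}=F^{-1}V^{m-1}$ and $\tau_{1-1/m}=F^{1-m}V$. Thus $M$ is tidy exactly when all the numbers
\[
\dim M/(FM+V^nM)\qquad\text{and}\qquad\dim M/(F^nM+VM),\qquad n\ge1,
\]
take the largest value that the slopes allow. For $n=1$ this is the $a$-number. It follows that $\CZ$ is closed.

\begin{theorem}\label{ThmMain}
For every $\BX$ we have $\pi(\tube{\CZ})=\CF_a^\an$. More precisely, for every pair $(U,H)$ and every $N\ge0$ there are lattices $T_0,\dots,T_N\subset U$ such that $M(T_0)$ is tidy and $M(T_i)=V^iM(T_0)$.
\end{theorem}

The proof contracts $H$ by a rational cocharacter, in the spirit of \cite{Sch}, and ends with a variant of the lattice argument in \cite[Proposition 2.17]{RZ}.

\begin{proof}
Isogenies do not change the period, so by Theorem~\ref{ThmHartl} it suffices to prove the second assertion. We use induction on $h$, the case $h\le1$ being trivial. For $m>h$ every module of rank $h$ is $\frac1m$-tidy, because $V^h$ is divisible by $p$ on its connected part. Dually it is $(1-\frac1m)$-tidy. So only finitely many $\theta$ matter.

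The assertion is invariant under duality, since $(V^iM)^\vee=p^{-i}V^iM^\vee$. Let $\lambda$ be the least slope of $\CE:=\CE(U,H)$. We may thus assume that either $\lambda<\frac12$ or all slopes equal $\frac12$. Let $m$ be the largest integer with $1\le m\le h$ and $\lambda<\frac1m$. Since $U$ generates $\CE$ generically, some $u\in U$ is not a section of the Harder-Narasimhan step $\CE^{\ge1/m}$. Then $u\notin H$, for otherwise $u$ would factor through a map $\CO(1)\to\CE$. So the quotient pair $(U'',H'')$, with $U''=U/\BQ_pu$, has the bundle $\CE''=\CE/\CO u$.

\emph{The bundles $\CE$ and $\CE''$ have the same slopes $>\frac1m$.} Consider the integer $m\deg-\rk$ on subsheaves of a bundle. It is maximal on the step of slopes $>\frac1m$, and every subsheaf where it is maximal lies between this step and the step of slopes $\ge\frac1m$. Let $n_0$ be the maximum for $\CE$. The preimage in $\CE$ of a subsheaf of $\CE''$ contains $u$, so its value is at most $n_0-1$. Hence the subsheaf itself has value at most $n_0$. This bound is attained by $\CE^{>1/m}$, which injects into $\CE''$. So its image contains $\CE''^{>1/m}$. It is also contained in $\CE''^{>1/m}$ because of its slopes, and the claim follows. In particular $\CE$ and $\CO\oplus\CE''$, which have the same rank and degree, have the same $\nu_\theta$ for all $\theta\ge\frac1m$.

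By induction choose $T_0'',\dots,T_N''\subset U''$, and let $M''$ be the tidy reduction of $T_0''$. Choose a splitting $U=\BQ_pu\oplus U''$ and set
\[
T_{a,i}:=p^{-a}\BZ_pu\oplus T_i'',\qquad M_a:=M(T_{a,0}).
\]
Let $z_a$ act as $p^a$ on $u$ and trivially on $U''$. It identifies $(T_{a+j,i},H)$ with $(T_{j,i},z_aH)$. As $H$ is the graph of a map $H''\to Cu$, we have $z_aH\to0\oplus H''$ for $a\to\infty$. For the limit pair the reduction of $T_{j,i}$ is $p^{-j}I\oplus V^iM''$, where $I=VI$ is the module of $\BQ_p/\BZ_p$. Proposition~\ref{PropSemi} and Lemma~\ref{LemTidy} now show for $a\gg0$ that $M(T_{a,i})=V^iM_a$, and that $M_a$ is $\theta$-tidy for all $\theta\in\Theta$ with $\theta\ge\frac1m$. If $m=h$ we are done.

Otherwise put $\tau:=p^{-1}V^{m+1}$. All slopes of $\CE$, hence of its quotient $\CE''$, are $\ge\frac1{m+1}$. Therefore $\tau M''\subset M''$, while $\tau I=p^{-1}I$. Proposition~\ref{PropSemi} gives
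\[
\tau M_a\subset M_{a+1}\qquad\text{for }a\gg0.
\]
Suppose that $\tau M_a\not\subset M_a$ for all $a\ge a_0$, with $a_0$ large. Since $M_{a+1}/M_a$ has length one, we get $M_{a+1}=M_a+\tau M_a$. So the strictly increasing chain $(M_a)$ stays inside $\sum_{n\ge0}\tau^nM_{a_0}$. But this sum is a lattice, because $\tau$ has no negative slope. Hence $\tau M_a\subset M_a$ for arbitrarily large $a$.

Such an $M_a$ is $\frac1{m'}$-tidy for all $m'>m$. If $\lambda<\frac12$, then $m\ge2$ and we have covered all of $\Theta$. If all slopes are $\frac12$, then $FM_a=VM_a$, which also implies that $M_a$ is tidy.
\end{proof}

Consider the following condition on $D$.
\begin{itemize}
\item[$(*)$] For every $m\ge2$, the part of $D$ with slopes in $(\frac1{m+1},\frac1m)$ is zero, or simple of a slope $d'/h'$ with $h'\equiv\pm1\bmod d'$. The same holds for the isocrystal of $\BX^\vee$.
\end{itemize}

\begin{corollary}\label{CorMin}
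If $\BX$ is minimal and satisfies $(*)$, then $\CZ$ is the $J$-orbit of the base point, and
\[
\CF^\an_a=\bigcup_{j\in J}j\cdot\pi(\tube{\BX}).
\]
Thus $J\cdot\CP(\BX)$ is the set of all weakly admissible closed points. Condition $(*)$ holds if all slopes lie in $\Theta\cup\{0,1\}$, if $\min(c,d)\le3$, or if $h\le9$.
\end{corollary}

\begin{proof}
We show that tidy modules satisfying $(*)$ are minimal. A tidy module is the direct sum of its parts with slope in $\Theta\cup\{0,1\}$ and of its parts with slopes between two consecutive elements of $\Theta$. By duality it suffices to treat a part $M$ with slopes in $(0,\frac12]$.

If the slope is $\frac1m$, then $M$ is spanned by the invariants of $\tau_{1/m}$. They form a free module over the maximal order $W(\BF_{p^m})[V]$, where $V^m=p$. So $M$ is minimal.

Next let $M$ have height $h'$, dimension $d'$ and slopes in $(\frac1{m+1},\frac1m)$. It is stable under $pV^{-m}$ and $p^{-1}V^{m+1}$, whose images have colengths $n_1=h'-md'$ and $n_2=(m+1)d'-h'$. Each simple summand contributes positively to both numbers, and $n_1+n_2=d'$. So $(*)$ says that $\min(n_1,n_2)=1$, and then Lemma~\ref{LemMin} applies. Finally, if $n_1,n_2\ge2$, then $\min(c,d)\ge d'\ge4$ and $h\ge h'=(m+1)n_1+mn_2\ge10$.
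\end{proof}

\begin{corollary}
Let $A$ be an abelian variety over $\bar\BQ_p$ with good reduction. If the reduction is supersingular, then $A$ has a $p$-power isogeny to an abelian variety with superspecial reduction. If $\dim A\le9$, it has one to an abelian variety whose reduction has a minimal Barsotti-Tate group.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{ThmMain} to $A[p^\infty]$. In the second case $(*)$ holds, because the parts of slopes $<\frac12$ and $>\frac12$ each have height at most $9$.
\end{proof}

For simple $D$ every point of $\CF$ is weakly admissible, and the translates under $J$ are not needed.

\begin{theorem}\label{ThmGroth}
Let $D$ be simple and $0<d<h$.

(a) If $\BX$ is minimal and $h\equiv\pm1\bmod\min(c,d)$, then $\pi(\tube{\BX})=\CF_a^\an$, and $\CP(\BX)$ consists of all closed points of $\CF$.

(b) For any $d$ and $h$, if $\CP(\BX)$ consists of all closed points of $\CF$, then $\BX$ is minimal.
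\end{theorem}

\begin{proof}
(a) Condition $(*)$ holds. Take $N=h-1$ in Theorem~\ref{ThmMain}. As $d$ is prime to $h$, the lattices $M(p^nT_i)=p^nV^iM(T_0)$ run through all minimal lattices, including that of $\BX$.

(b) Let $\Pi\in J$ be given by $e_n\mapsto e_{n+1}$, and put $E:=\BQ_p(\Pi)\cong\BQ_p(p^{1/h})$. Choose $L\in\CF(\bar K_0)$ stable under $E$, and let $(U,H)$ be its pair over $\Cp$. Then $\dim_EU=1$ and $H$ is a sum of eigenlines for $E$. So $H$ is defined over $\BQ_p(p^{1/h},\mu_h)$. The residue degree $f$ of this field satisfies $f\le\varphi(h)<h$.

Choose $\gamma\in\Gal(\bar\BQ_p/\BQ_p)$ which fixes this field and induces $x\mapsto x^{p^{-f}}$ on $k$. Theorem~\ref{ThmSW} gives isomorphisms $\gamma^*X(T)\cong X(T)$, compatible with isogenies and with $E$. They yield a semilinear automorphism $\psi$ of $D$ which commutes with $V$ and $E$ and preserves every $M(T)$. Since $E^\times$ is its own centralizer in $J$, we have $\psi=\varepsilon V^f$ with $\varepsilon\in E^\times$ and $\ord_p\varepsilon=-fd/h\notin\BZ$. So conjugation by $\varepsilon$ moves some element $a$ of the residue field $\BF_{p^h}$ of $\operatorname{End}(D)$. For $j:=1+[a]\Pi$ we obtain
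\[
j^{-1}\psi j\psi^{-1}=1+\Pi'\qquad\text{with}\qquad\ord_p\Pi'=1/h.
\]
Let $M$ be the module of $\BX$. As $L$ and $j^{-1}L$ lie in $\CP(\BX)$, both $M$ and $jM$ are of the form $M(T)$. So $\Pi'M\subset M$, and $M$ is minimal by Lemma~\ref{LemMin}.
\end{proof}

\begin{example}
Let $h=5$ and $d=3$. This is the case in which Hartl \cite{Ha1} showed that $\CF_a^\an\ne\CF^\an$. By Theorem~\ref{ThmGroth} every closed point of $\operatorname{Grass}(2,5)$ is the period of a deformation of the minimal group, and no other group of slope $\frac35$ has this property.
\end{example}

\section{The construction of counterexamples}\label{Sect4}

The set $\Theta$ in Theorem~\ref{ThmMain} can hardly be enlarged.

\begin{theorem}\label{ThmCounter}
Let $p$ be any prime and let $\theta=s/r\in(0,1)$ be in lowest terms. Assume
\[
\text{(a)}\quad \frac2s+\frac2{r-s}<1,\qquad\text{or}\qquad\text{(b)}\quad s<r-1,\quad\frac3{s+1}+\frac2{r-s-1}<1,\quad \gcd(r,6)=1.
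\]
Then there is a Barsotti-Tate group $X$ over the integers of a finite extension of $K_0$ such that no group isogenous to $X$ over $\CO_{\Cp}$ has a $\theta$-tidy special fibre. In particular none has a minimal special fibre. In case (a) the special fibre of $X$ can be taken isoclinic of slope $\theta$. In case (b) it can be taken simple with $rd-sh=1$.
\end{theorem}

We first build a sufficiently generic pair with two slopes close to $\theta$, all of whose reductions are almost minimal. Then we perturb it so that the two slopes merge.

Put $b=0$ in case (a) and $b=1$ in case (b). We choose coprime pairs $(d_1,h_1)$ and $(d_2,h_2)$, with sums $d$ and $h$, such that
\begin{equation}\label{EqNum}
rd_1-sh_1=-2,\quad rd_2-sh_2=2+b,\quad h_i\ge6r,\quad \frac{h_1}h>\frac2{r-s-b},\quad\frac{h_2}h>\frac{2+b}{s+b},
\end{equation}
and such that $h_i=g\ell_i$ with $g\in\{1,2,4\}$ and distinct primes $\ell_1,\ell_2\ne p$. For odd $r$ take $g=1$. The two equations then prescribe invertible classes for the $\ell_i$ modulo $r$. For even $r$ take $g=\gcd(r+2,2r)$ and require $sh_1\equiv-sh_2\equiv r+2\bmod 2r$. This prescribes invertible classes modulo $2r/g$ and makes the $d_i$ odd. By hypothesis the last two conditions in \eqref{EqNum} confine $\ell_1/\ell_2$ to a nonempty open interval. So the prime number theorem for arithmetic progressions provides the $\ell_i$. The slopes $\lambda_i:=d_i/h_i$ lie in $(0,1)$, and \eqref{EqNum} gives
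\begin{equation}\label{EqSlopes}
\frac{d-1}{h-1}\;\le\;\lambda_1\;<\;\lambda_2\;\le\;\frac d{h-1}.
\end{equation}
Let $D_i$ be simple of slope $\lambda_i$. We equip $D':=D_1\oplus D_2$ with the orthogonal sum $v$ of the two valuations and set $N_t:=\{v\ge t\}$ for $t\in\BR$. Let $\pi:\CG'^{\,\an}\to\CF'^{\,\an}$ be the period morphism for $D'$.

The next two steps constrain reductions by means of the Galois action. Galois constraints on reductions also underlie \cite[\S3.8]{CCO} and \cite{KLSS}, and CM groups all of whose reductions are stable under the maximal order were studied by Jing \cite{Jing}.

\begin{lemma}\label{LemCM}
There are totally ramified maximal subfields $E_i\subset\operatorname{End}(D_i)$, a finite extension $K/K_0$ splitting $E:=E_1\times E_2$, and a weakly admissible $E$-stable point $L_0\in\CF'(K)$ with the following property. If $\chi:\Gal(\bar K_0/K)\to\CO_E^\times$ is the character giving the action on its Tate module, then the $\BZ_p$-span of the image of $\chi$ contains the radical $\Fr$ of $\CO_E$.
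\end{lemma}

\begin{proof}
Let $E_0:=\BQ_p(p^{1/g})$, except that $E_0:=\BQ_2(\mu_8)$ if $p=2$ and $g=4$. Then $E_0K_0/K_0$ is Galois of degree $g$. Let $\varpi$ be a uniformizer of $E_0$ and put $E_i:=E_0(\Pi_i)$ with $\Pi_i^{\ell_i}=\varpi$. This field has degree $h_i$, so it embeds into $\operatorname{End}(D_i)$. As $E_iK_0$ is the only extension of $E_0K_0$ of degree $\ell_i$, there is a finite unramified $Q/\BQ_p$ such that both $E_iQ$ are Galois over $\BQ_p$. Put $K':=E_1E_2Q$ and $K:=K'K_0$.

For an embedding $\iota:E_i\to E_iQ$ let $\zeta_\iota$ be the residue class of $\Pi_i/\iota(\Pi_i)$. These classes are not all equal. So there is a set $\Phi_i$ of $d_i$ embeddings with $\sum_{\iota\in\Phi_i}\zeta_\iota\ne0$. Define $L_0$ by requiring that $E$ act on $D'_K/L_0$ through $\Phi_1\sqcup\Phi_2$. It is weakly admissible because the $D_i$ are simple.

A crystalline character of $\Gal(\bar K_0/K)$ is determined by its Hodge-Tate weights, so $\chi$ is a product of Lubin-Tate characters. By local class field theory its image consists of the elements
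\[
\Bigl(\prod_{\iota\in\Phi_i}\iota^{-1}N_{K'/\iota E_i}(x)\Bigr)_{i=1,2},\qquad x\in\CO_{K'}^\times.
\]
Take $x=1+[a]\Pi_1$ with $a$ in the residue field of $Q$. The first component is congruent to $1+\ell_2\Tr(a\sum_{\Phi_1}\zeta_\iota)\Pi_1$ modulo $\Pi_1^2$, and we choose $a$ so that this trace to $\BF_p$ is nonzero. The second component is congruent to $1$ modulo $\varpi$, because $N_{K'/E_2Q}(x)=1\pm[a]^{\ell_1}\varpi$. So the span, which is a ring, contains an element congruent to $(\Pi_1,0)$ modulo $\Fr^2$. By symmetry it contains one congruent to $(0,\Pi_2)$. The powers of these two elements span $\Fr$.
\end{proof}

\begin{proposition}\label{PropGauss}
There is a field $C\supset\Cp$ with residue field $k$, and an admissible point $L\in\CF'(C)$ whose pair $(U,H)$ has the following properties.
\begin{enumerate}
\item[(a)] Every $M(T)$ is stable under $\Fr$.
\item[(b)] There are decreasing lattices $\Lambda_t\subset U$ with $\Lambda_{t+1}=p\Lambda_t$ and $M(\Lambda_t)=N_t$.
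\item[(c)] In an affine chart defined over $\Cp$, the absolute values of the $cd$ coordinates of $L$ are multiplicatively independent modulo $p^\BQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
An eigenbasis of $D'_K$ for $E$ gives coordinates $z_1,\dots,z_{cd}$ centered at $L_0$, which $\CO_E^\times$ multiplies by units. Let $P$ be a small closed polydisc over $\Cp$ in these coordinates, with radii independent modulo $p^\BQ$, and let $\xi$ be its Gauss point. Then $\CH(\xi)$ is the field of Laurent series converging at these radii, and its residue field is $k$. Let $C$ be the completed algebraic closure of $\CH(\xi)$, and let $L$ be the resulting point. This gives (c).

Over $L_0$ the $\CO_E$-stable lattices of the Tate module reduce to all the $\CO_E$-stable lattices of $D'$. So (b) holds at $L_0$. If $P$ is small, then $\pi$ has a section through $\Lambda_0$ on a neighborhood of $P$, along which the $p$-torsion is constant. Its subgroups $\Lambda_t/\Lambda_0$ for $-1\le t\le0$ define finitely many further sections. Since tubes are open, (b) holds at $L$ if $P$ is small enough.

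The space $\pi^{-1}(P)$ parametrizes the lattices in the rational Tate module; see \cite[\S6]{dJ} and \cite{Ha2}. So it is a disjoint union of connected finite \'etale coverings $P_\alpha$ of $P$, whose Galois closures have $p$-power degree.

\emph{Each $P_\alpha$ has only one point $\xi_\alpha$ above $\xi$.} Otherwise a decomposition group is a proper subgroup of a $p$-group, and $P$ has a connected $\BZ/p\BZ$-covering which splits at $\xi$. The covering extends to a slightly larger strictly affinoid polydisc, which has trivial Picard group. So it is given by a $p$-th root of a unit $f\in\CO(P)$ with $f(0)=1$, and $f=y^p$ for some $y\in\CH(\xi)$ with $|y-1|<1$. Fix $i$. By successive approximation $y=y_+y_-$ with $|y_\pm-1|<1$, where $y_+$ involves only nonnegative and $y_--1$ only negative powers of $z_i$. Then $y_-^p=f/y_+^p$ involves no negative powers. Thus $y_-^p=1$, and so $y_-=1$. As $i$ was arbitrary, $y\in\CO(P)$. This contradicts connectedness.

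For $\gamma\in\Gal(\bar K_0/K)$ consider the automorphism $\chi(\gamma)^{-1}\circ\gamma$ of $\CG'^{\,\an}\widehat\otimes\Cp$, where $\chi(\gamma)$ acts as an automorphism of $D'$. It covers an automorphism preserving $P$ and $\xi$. It fixes every point above $L_0$, since $\gamma$ acts on the lattices there through $\chi(\gamma)$. Hence it preserves every $P_\alpha$ and fixes every $\xi_\alpha$. The specialization of $\xi_\alpha$ is a $k$-point, and $\gamma$ acts trivially on the special fibre. So this point is fixed by $\chi(\gamma)$. All $M(T)$ arise in this way, and Lemma~\ref{LemCM} gives (a).
\end{proof}

From now on $(U,H)$ denotes this pair. The next proof is a count of parameters of the kind used in \cite{BFH}.

\begin{lemma}\label{LemGeneric}
Every subquotient of $(U,H)$ of dimension $<h$ is isoclinic. For every subspace $U'\subset U$ we have $\dim(H\cap U'_C)=\max(0,\dim U'-c)$.
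\end{lemma}

\begin{proof}
In this proof fields are complete algebraically closed subfields of $C$ containing $\Cp$. Let $\rho(C_1/C_0)$ be the $\BQ$-dimension of $|C_1^\times|/|C_0^\times|$. It is additive in towers, and adjoining $n$ elements to a field or to its tilt contributes at most $n$. For coprime $0<a\le a'$ the sections of $\CO(a/a')$ are functorially parametrized by $\mathfrak m_{C^\flat}^{\,a}$, the set of $a$-tuples in the maximal ideal of the tilt \cite[Proposition II.2.5]{FS}. So if a bundle $\CE_0$ over $C_0$ has slopes $\le1$, then each of its sections over $C$ is defined over a field $C_1$ with
\begin{equation}\label{EqRank}
\rho(C_1/C_0)\le\deg\CE_0^{>0}.
\end{equation}
Call a pair with invariants $h=c+d$ \emph{generic} if its slopes lie in $(0,1)\cap[\frac{d-1}{h-1},\frac d{h-1}]$, and if its bundle $\CE$ has a model over some field $C_0$ such that every field of definition $C_1\supset C_0$ of the Hodge filtration $L$ has $\rho(C_1/C_0)\ge cd$. This notion is self-dual. Our pair is generic by \eqref{EqSlopes} and Proposition~\ref{PropGauss}(c).

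Take any generic pair and $0\ne u\in U$. We claim that $u\notin H$, that the quotient by $u$ is isoclinic, and that it is generic if $c\ge2$. The first point holds because $\Hom(\CO(1),\CE)=0$. So the quotient has the bundle $\CE''=\CE/\CO u$, and its Hodge filtration $L/Cu$ lies in a Grassmannian of dimension $(c-1)d$. If $u$ is defined over $C_1$, then so is $\CE''$, and a field of definition of $L/Cu$ over $C_1$ is one for $L$. Therefore
\begin{equation}\label{EqLower}
\rho(C_1/C_0)\ge d\qquad\text{for every field of definition $C_1$ of $u$.}
\end{equation}
By \eqref{EqRank} we can achieve equality, and then $L/Cu$ satisfies the required condition over $C_1$.

It remains to see that $\CE''$ is semistable. Otherwise let $\CO(\mu)$, of rank $n$, be a summand of least slope. Then $0<\mu<\frac d{h-1}$. Put $\phi(x):=\sum\max(0,x-\lambda)$, where $\lambda$ runs through the $h$ slopes of $\CE$. By \eqref{EqRank} the surjection $\CE\to\CO(\mu)$ is defined over a field with $\rho\le n\phi(\mu)$. Its kernel has slopes in $[0,1]$ and degree $d-n\mu$, and contains $u$. So $u$ is defined over a field with $\rho\le d+n(\phi(\mu)-\mu)$. The convex function $\phi(x)-x$ vanishes at $0$ and at $\frac d{h-1}$, and is negative for small $x>0$. Hence $\phi(\mu)<\mu$, contradicting \eqref{EqLower}. This proves the claim.

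Dually, passing to a hyperplane lowers $d$ by one and gives an isoclinic pair, which is generic if $d\ge2$. The lemma follows by iteration, because all subquotients of a pair with $cd=0$ are isoclinic.
\end{proof}

This allows us to control all lattices at once near $H$. The idea is that of the canonical subgroup: for a distant lattice, a power of Frobenius lifts.

\begin{proposition}\label{PropFinite}
Let $(U,H_n)$ be pairs over $\Cp$ with $H_n\to H$. There is a finite set $\CT$ of lattices such that, for $n\gg0$, every $M_n(T)$ is of the form $p^iV^jM_n(T')$ with $T'\in\CT$ and $i,j\in\BZ$.
\end{proposition}

\begin{proof}
Every lattice can be written as $T=\bigoplus p^{-a_i}\BZ_pu_i$, with a basis $(u_i)$ of $\Lambda_0$ and $a_1\ge\dots\ge a_h$. Let $\|T\|$ be the Euclidean distance from $(a_i)$ to the diagonal of $\BR^h$. Up to scaling, only finitely many lattices have $\|T\|$ below a given bound. So if the proposition fails, we find along a subsequence lattices $T_n$ with $\|T_n\|\to\infty$, such that $\|T_n\|$ is least among all $T$ with $M_n(T)\in p^\BZ V^\BZ M_n(T_n)$.

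Passing to a further subsequence, we may assume that the bases adapted to the $T_n$ converge to a basis $(u_i)$. After moving $(T_n,H_n)$ by elements of $\operatorname{GL}(\Lambda_0)$ tending to $1$, they all equal $(u_i)$. We may also assume that each gap $a_{n,i}-a_{n,i+1}$ is constant or tends to infinity. The unbounded gaps cut $\{1,\dots,h\}$ into at least two blocks. Write $T_n=z_nT$, where $T$ is a fixed diagonal lattice and $z_n$ is a power of $p$ on each block.

By Lemma~\ref{LemGeneric}, $H$ is the graph of a map from $\langle u_{c+1},\dots,u_h\rangle$ to $\langle u_1,\dots,u_c\rangle$. The same holds for $H_n$ if $n\gg0$, with bounded matrix entries. Applying $z_n^{-1}$ keeps the entries inside a block and makes the others tend to zero. Hence $z_n^{-1}H_n\to H_{\rm gr}$, where $(U,H_{\rm gr})$ is the direct sum of the subquotients of $(U,H)$ defined by the blocks.

These subquotients are isoclinic by Lemma~\ref{LemGeneric}. Let $\mu_i$ be the slope of the block containing $i$. An isoclinic lattice of slope $\mu$ over $k$ is defined over a finite field, so it is preserved by $p^{-q\mu}V^q$ for sufficiently divisible $q>0$. For such a $q$ let $T'$ arise from $T$ by multiplying each $u_i$ by $p^{-q\mu_i}$. Then $M_{\rm gr}(T')=V^{-q}M_{\rm gr}(T)$. By Proposition~\ref{PropSemi} we get $M_n(z_nT')=V^{-q}M_n(T_n)$ for $n\gg0$. On the other hand
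\[
\|z_nT'\|^2-\|T_n\|^2\;=\;2q\sum_{i<h}(a_{n,i}-a_{n,i+1})\Bigl(\mu_1+\dots+\mu_i-\frac{id}h\Bigr)+O(1).
\]
At an unbounded gap Lemma~\ref{LemGeneric} gives $\mu_1+\dots+\mu_i=\max(0,i-c)<id/h$. So the right side tends to $-\infty$, contradicting the choice of $T_n$.
\end{proof}

We now merge the two slopes. Let $e\in D_1$ and $e'\in D_2$ be the standard basis vectors of valuation $0$. Let $\kappa$ be an algebraic closure of $k(\!(y)\!)$, with valuation ring $R_0$. On $D'\otimes_W W(R_0)$ define a linear map $S$ by
\[
S(e)=[y]e+e',\qquad S(e')=e,
\]
fixing the other standard basis vectors, and put $V_y:=S\circ V$. The map $S$ is an automorphism of each $N_t\otimes W(R_0)$. So these are Dieudonn\'e modules for $V_y$. By Berthelot's equivalence over perfect valuation rings \cite{Ber}, they define a Barsotti-Tate group $Y$ over $R_0$, belonging to $t=0$, and flat subgroups $Y_t\subset Y[p]$ for $-1\le t\le0$.

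Let $(\BX,\BX_t)$ be the special fibre of $(Y,Y_t)$. Its isocrystal is $D:=(D',V_0)$, obtained by setting $y=0$. We have $V_0^{h_1}e=p^{d_1}e'$ and $V_0^he=p^de$, and the $V_0^ie$ span $D$. So $D$ is isoclinic of slope $d/h$. Moreover
\begin{equation}\label{EqVal}
v(V_0^ie)=i\lambda_1\qquad\text{for }0\le i\le h_1.
\end{equation}

\begin{lemma}\label{LemFamily}
Over $\kappa$ there is an isomorphism $(D',V_y)\cong(D',V)$ which preserves $v$.
\end{lemma}

\begin{proof}
Since $S$ is an isometry, $\lambda_1\le v(V_yx)-v(x)\le\lambda_2$ for $x\ne0$. So the slopes of $V_y$ lie in $[\lambda_1,\lambda_2]$. Let $D_1^y$ be the part of slope $\lambda_1$ and $D_2^y$ the sum of the others.

As $[y]$ is a unit of $W(\kappa)$, the map $\pr_1\circ S$ is an isometry of $D_1$. Hence $v(\pr_1x)=v(x)$ implies $v(\pr_1V_yx)=v(V_yx)=v(x)+\lambda_1$. So $v(V_y^nx)=v(x)+n\lambda_1$ for $x\in D_1$ and $n\ge0$. It follows that $D_1\cap D_2^y=0$ and $\dim D_1^y\ge h_1$. The slopes add up to $h_1\lambda_1+h_2\lambda_2$. Therefore $D_i^y$ has dimension $h_i$ and slope $\lambda_i$. Comparing determinants, we see that $V_y$ raises $v$ by exactly $\lambda_i$ on $D_i^y$.

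For $x_i\in D_i^y$ with $x_1\ne0$, and for $n\gg0$, we obtain
\[
v(x_1+x_2)\le v\bigl(V_y^n(x_1+x_2)\bigr)-n\lambda_1=v(x_1),
\]
with equality if $x_1+x_2\in D_1$. So the sum $D_1^y\oplus D_2^y$ is orthogonal, and $v$ takes the same values on $D_1^y$ as on $D_1$. Counting values modulo $\BZ$ with multiplicity, the same follows for $D_2^y$ and $D_2$. Apply Lemma~\ref{LemMin} to $p^aV_y^{a'}$ with $a+a'\lambda_i=1/h_i$. It shows that the lattices $\{v\ge t\}\cap D_i^y$ form the chain of minimal lattices of $D_i^y$. So an isomorphism $D_i^y\cong D_i$ matching the lattices for $t=0$ preserves $v$.
\end{proof}

\begin{proposition}\label{PropApprox}
There are deformations $X_n$ of $\BX$ over the integers of finite extensions of $K_0$, and identifications $T_pX_n=\Lambda_0$, such that $H_n\to H$ and $M_n(\Lambda_t)=N_t\subset D$ for all $t$.
\end{proposition}

\begin{proof}
Choose a complete algebraically closed extension $C'$ of $C$ with residue field $\kappa$, and let $R\subset\CO_{C'}$ be the preimage of $R_0$. This is a $p$-adically complete valuation ring of $C'$ which dominates $\CO_C$. By Proposition~\ref{PropGauss}(b) and Lemma~\ref{LemFamily}, the groups $X(\Lambda_0)_{\CO_{C'}}$ and $Y$, with their subgroups indexed by $t$, become isomorphic over $\kappa$. Patching their free Hopf algebras over $R=\CO_{C'}\times_\kappa R_0$ gives a Barsotti-Tate group over $R$ with flat subgroups. Its Hodge-Tate map is a matrix $\alpha\in R^{c\times h}$ with kernel $H_{C'}$.

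This matrix defines a point of a $K_0$-analytic affine space. Choose a decreasing basis of neighborhoods $\Omega_n$ of this point, each given by finitely many inequalities $|f|<|a|$ or $|f|>|a|$, with polynomials $f$ over $K_0$ and $a\in\bar K_0^\times$. For each $n\ge1$ the following data exist over $R$:
\begin{itemize}
\item a truncated Barsotti-Tate group $G$ of level $n$, with flat subgroups $G_t$;
\item an isomorphism of the special fibre of $(G,G_t)$ with $(\BX[p^n],\BX_t)$;
\item an isomorphism $p^{-n}\Lambda_0/\Lambda_0\cong G(R)$ carrying $\Lambda_t/\Lambda_0$ to $G_t(R)$;
\item a matrix over $R$ which satisfies the inequalities defining $\Omega_n$ for the valuation of $R$, and which modulo $p^n$ represents the Hodge-Tate map $G(R)\to\omega_{G^\vee}$ in some basis of $\omega_{G^\vee}$.
\end{itemize}
Only finitely many subgroups occur. Written in terms of the structure constants of free Hopf algebras, the existence of these data is a first order statement about the valued field $(C',R)$ with parameters in $\bar K_0$. The theory of algebraically closed nontrivially valued fields is model complete \cite{Rob}. So the data also exist over the integers of $\bar K_0$, and hence over the integers of a finite extension of $K_0$.

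By \cite[Th\'eor\`eme 4.4]{Ill}, a deformation of $\BX[p^n]$ over such a ring extends to a deformation $X_n$ of $\BX$. The subgroups $G_t$ show that $M_n(\Lambda_t)=N_t$. In a suitable basis the Hodge-Tate matrix of $X_n$ is congruent modulo $p^n$ to a point of $\Omega_n$. So these matrices converge to $\alpha$. As $\alpha$ has rank $c$, their kernels converge to $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmCounter}]
Take the $X_n$ from Proposition~\ref{PropApprox} and the set $\CT$ from Proposition~\ref{PropFinite}. Put $\varepsilon:=1/(3r)$.

Let $T\in\CT$. The lattice $\CO_EM(T)\subset D'$ has the form $(N_{t_1}\cap D_1)\oplus(N_{t_2}\cap D_2)$, and $V^j$ replaces $t_i$ by $t_i+j\lambda_i$. For a suitable $j$ these two numbers differ by at most $\lambda_2-\lambda_1\le\frac1{h-1}\le\varepsilon/2$. Let $t$ be the smaller one. By Proposition~\ref{PropGauss}(a) we have $\Fr\,\CO_EM(T)\subset M(T)$, and $1/h_i\le\varepsilon/2$. Hence
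\[
M(\Lambda_{t+\varepsilon})\subset V^jM(T)\subset M(\Lambda_t).
\]
By Proposition~\ref{PropSemi} these finitely many inclusions also hold for $M_n$ if $n\gg0$. Fix a large $n$ and put $X:=X_n$. By Proposition~\ref{PropFinite}, for \emph{every} lattice $T$ there are $j$ and $t$ with
\[
N_{t+\varepsilon}\subset V_0^jM_n(T)\subset N_t.
\]
We have $rd-sh=b$, so $D$ has the asserted slope, and this slope is $\ge\theta$. By Lemma~\ref{LemTidy} it remains to show that no lattice between $N_{t+\varepsilon}$ and $N_t$ is stable under $\tau:=p^{-s}V_0^r$.

Choose $w\in\frac1r\BZ$ with $t+2\varepsilon\le w<t+2\varepsilon+\frac1r$. Write $w=a+i\theta$ with integers $a$ and $0\le i<r$, and put $x:=p^aV_0^ie$. Since $\lambda_1=\theta-2/(rh_1)$, formula \eqref{EqVal} gives
\[
v(\tau^mx)=w-\frac{2(i+mr)}{rh_1}\qquad\text{for }m\ge0\text{ with }i+mr\le h_1.
\]
Now $2/h_1\le\varepsilon$. For $m=0$ the value is therefore at least $t+\varepsilon$, so $x\in N_{t+\varepsilon}$. For the largest $m$ it is less than $w-\frac2r+\varepsilon<t$, so $\tau^mx\notin N_t$.
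\end{proof}

\begin{corollary}
For every $p$ there is a dense set of slopes $d/h\in(0,1)$ such that, for every $\BX$ with simple isocrystal of that slope, $\CP(\BX)$ misses a closed point of $\CF$.
\end{corollary}

\begin{proof}
The slopes $\theta+\frac1{rh}$ from Theorem~\ref{ThmCounter}(b) are dense, as one sees by taking large primes $r$. That theorem excludes the minimal $\BX$, and Theorem~\ref{ThmGroth}(b) excludes all others.
\end{proof}

\begin{example}
For $\theta=\frac5{11}$ and $p\ne73,83$ we can take $(d_1,h_1)=(33,73)$ and $(d_2,h_2)=(38,83)$. So $\frac{71}{156}$ is such a slope.
\end{example}

\begin{remark} (on the remaining cases.)
A $\theta$-tidy reduction always exists if $\min(s,r-s)=1$, by Theorem~\ref{ThmMain}. It need not exist if $\min(s,r-s)\ge3$ and $r\ge9$, by Theorem~\ref{ThmCounter}(a). We have not decided the cases $\min(s,r-s)=2$ and $\theta=\frac37,\frac47,\frac38,\frac58$. We also have no description of $\CP(\BX)$ for arbitrary $\BX$.
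\end{remark}

\end{document}
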